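# The Dirichlet problem at infinity for harmonic and Hermitian harmonic maps with continuous boundary data

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $m\ge3$ and $n\ge 2$. We prove that a continuous map $\partial\mathbb H^m\to\partial\mathbb H^n$ is the boundary value of a harmonic map $\mathbb H^m\to\mathbb H^n$ if and only if it is not constant. The target may be any pinched Hadamard manifold, and the domain any Hadamard manifold of dimension at least three, including $\mathbb R^m$. The theorem also holds for Hermitian harmonic maps. In dimension two we prove that every homeomorphism of the circle extends to a harmonic diffeomorphism of $\mathbb H^2$.

## 1. Introduction

The Dirichlet problem at infinity asks which continuous maps between the ideal boundaries of negatively curved spaces extend to harmonic maps of the interiors. It is stated in this form in [Do, DT]. The existing theory treats two kinds of nondegenerate data.

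* **Differentiable data.** Li and Tam [LT] solved the problem between real hyperbolic spaces for $C^1$ maps with nowhere vanishing differential. Donnelly [Do] treated rank one symmetric spaces, and Akutagawa and Matsumoto [AM] treated asymptotically hyperbolic manifolds.
* **Data controlled uniformly at all scales.** Marković [Ma], Lemm–Marković [LM] and Benoist–Hulin [BH] proved the Schoen–Li–Wang conjecture and its extension to pinched Hadamard manifolds. This covers quasisymmetric boundary maps. Pankka and Souto [PS] treated quasiregular maps. Tošić [To] and Riestenberg–Smillie [RS] gave uniform non-collapsing and stability conditions under which a coarsely Lipschitz map is at bounded distance from a harmonic map.

Less is known for the Hermitian harmonic maps of Jost and Yau [JY]. The existence theorems of Ni [Ni] and Grunau–Kühnel [GK] require an initial map whose tension field decays at infinity. Grunau and Kühnel observed that even the identity of the Poincaré ball fails their requirement, and they left that case open.

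To my knowledge, the problem was open for general continuous data, for general smooth data, and for general homeomorphisms of the circle.

### Results

Let $\overline M=M\cup\partial M$ be a compact connected topological manifold with nonempty boundary. Give its interior $M$ a smooth Riemannian metric and a smooth vector field $V$, with no condition near $\partial M$. Put
$$L=\Delta+V,\qquad \tau(u)=\operatorname{tr}\nabla du+du(V).$$
We call $u$ *harmonic* if $\tau(u)=0$. Ordinary harmonic maps are the case $V=0$. Hermitian harmonic maps are the case of a vector field determined by the torsion of the Hermitian metric [CJW]. We assume transience:

**(T)** There is a smooth function $s>0$ on $M$ with $Ls<0$.

Let $Y$ be a complete simply connected manifold of dimension at least two, with sectional curvature in $[-b^2,-1]$. Let $\overline Y=Y\cup\partial Y$ be its visual compactification. A *harmonic extension* of $\varphi:\partial M\to\partial Y$ is a continuous map $\overline M\to\overline Y$ that equals $\varphi$ on $\partial M$ and restricts to a smooth harmonic map $M\to Y$. This restriction is automatically proper.

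**Theorem A.** *Suppose $m=\dim M\ge3$ and (T) holds. Let $\varphi:\partial M\to\partial Y$ be continuous.*

1. *If $\varphi$ is constant, it has no harmonic extension.*
2. *If $\varphi$ is nonconstant on each component of $\partial M$, it has a harmonic extension $u$.*
3. *In (2), suppose also that $\varphi$ is onto. Let $K\subset M$ be compact with $M\setminus K$ connected, and let $u_0$ be a harmonic map from a neighbourhood of $K$ to $Y$. Then $u$ can be chosen arbitrarily close to $u_0$ on $K$.*

On a Hadamard manifold of dimension at least three, with $V=0$, Laplacian comparison gives (T) with $s=(1+d(x_0,\cdot)^2)^{-1/2}$. On a bounded domain in $\mathbb C^k$ with any Hermitian metric, one can take $s=\mathrm{const}-|z|^2$.

**Corollary.** *In each of the following settings, a continuous map $\partial M\to\partial Y$ has a harmonic extension if and only if it is nonconstant:*

* *ordinary harmonic maps from any Hadamard manifold of dimension at least three, with its visual boundary;*
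* *Hermitian harmonic maps from any bounded smooth domain in $\mathbb C^k$, $k\ge2$, with connected boundary and an arbitrary Hermitian metric.*

Dimension two requires a different argument.

**Theorem B.** *Every homeomorphism of the unit circle extends to a homeomorphism of the closed disc that is a harmonic diffeomorphism of $\mathbb H^2$.*

The Corollary gives Hermitian harmonic self-maps of the Poincaré ball with the identity as boundary value. In §6 we add an elementary observation: contrary to the expectation in [GK], there is even a diffeomorphism with this property.

These are existence theorems. They give no growth bounds, and Theorem A(3) shows that uniqueness fails badly. For two-dimensional domains we do not treat data other than circle homeomorphisms.

### Method

To prove Theorem A, we first add forces that pull the map towards values of $\varphi$. If the forces are strong enough, the resulting equation has a solution with boundary value $\varphi$.

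We then remove the forces. In dimension at least three, a force can be concentrated near a curve at arbitrarily small cost. Near that curve the map runs far out towards an ideal point, and it can be made to take values in a single geodesic. There the equation is linear, so Runge approximation moves the force along the curve. Repeating this pushes every force out to infinity.

The linear step is the Lax–Malgrange duality argument [La, Ml]. Harmonic maps that tend to ideal points along sets of codimension at least two appear in Weinstein's work [We].

## 2. Preliminaries

### The target

Fix $o\in Y$, and write $d_o=d(o,\cdot)$ and $d_{\mathcal C}=d(\mathcal C,\cdot)$. The Busemann function $b_\xi$ of $\xi\in\partial Y$ is convex and $C^2$ [HI], and $-\nabla b_\xi$ is the unit vector pointing to $\xi$. We use three further facts.

**(Y1)** Each $\xi\in\partial Y$ has a basis of neighbourhoods $\overline{\mathcal C}$ with $\mathcal C\subset Y$ closed and convex.

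Indeed, the sets $\{p:(p|\xi)_o\ge t\}$ defined by the Gromov product are uniformly quasiconvex. By [An, Bo], their convex hulls lie within a uniform distance of them.

**(Y2)** If $\xi_1,\xi_2,\xi_3$ are distinct and $P=\sum b_{\xi_l}$, then $\langle\nabla d_o,\nabla P\rangle\ge\frac12$ outside a compact set.

At each point, hyperbolicity shows that two of the three functions are at least $d_o-\mathrm{const}$. The third is at least $-d_o-\mathrm{const}$. Thus $P\ge d_o-\mathrm{const}$, and convexity along rays from $o$ gives the claim.

**(Y3)** If $\mathcal C$ is closed and convex, $\xi\in\overline{\mathcal C}\cap\partial Y$ and $d_{\mathcal C}(p)\ge1$, then $\langle\nabla d_{\mathcal C},\nabla b_\xi\rangle(p)\ge\tanh1>\frac12$.

The triangle formed by $p$, its projection to $\mathcal C$, and $\xi$ has angle at least $\pi/2$ at the projection. Comparison with $\mathbb H^2$ bounds its angle at $p$ by the angle of parallelism.

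We also use the following form of the maximum principle. Let $\beta$ be convex on $Y$ and differentiable at $v(x)$, with $v,\psi$ of class $C^2$. If $\beta\circ v-\psi$ has a local maximum at $x$, then
$$\langle\nabla\beta,\tau(v)\rangle(x)\le L\psi(x).\tag{1}$$
To see this, replace $\beta$ by its affine support function in normal coordinates at $v(x)$.

### A potential norm

For a smooth domain $\Omega\Subset M$, let $G_\Omega f$ solve $-LG_\Omega f=f$ with zero boundary values. For a locally bounded measurable function or vector field $f$, set
$$\|f\|_*=\sup_\Omega\ \sup_{x\in\Omega}G_\Omega|f|(x).$$
This quantity is subadditive and monotone in $|f|$. For bounded $\psi\in W^{2,m}_{\rm loc}(M)$, the maximum principle gives
$$|f|\le-L\psi+|f_1|\quad\Longrightarrow\quad\|f\|_*\le\operatorname{osc}\psi+\|f_1\|_*.\tag{2}$$
The bounded function $1-e^{-s}$ is strictly superharmonic. Hence some positive continuous function has finite norm.

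For every compact $Q\subset M$ we also have
$$\|f\|_*\le C_Q\|f\|_{L^m}\qquad\text{if }\operatorname{supp}f\subset Q.\tag{3}$$
For the proof, fix $\Omega\supset Q$ and a cutoff $\theta\in C_c^\infty(\Omega)$ equal to $1$ near $Q$. Apply (2) with $\psi=\theta G_\Omega|f|$. By elliptic estimates, both $\psi$ and the compactly supported commutator term are bounded by $C\|f\|_{L^m}$.

### The forced equation

A *source* is a pair $(a,\xi)$ with $0\le a\in C_c^\infty(M)$ and $\xi\in\partial Y$. A *force* is a locally finite sum over sources,
$$F(x,p)=\sum_i a_i(x)\nabla b_{\xi_i}(p).$$

**Lemma 1.** *Let $F$ be a force. The equation $\tau(v)=F(x,v)$ has a $C^2$ solution on every smooth domain $\Omega\Subset M$, for any smooth boundary values. A locally uniformly bounded sequence of solutions on domains exhausting $M$ subconverges in $C^2_{\rm loc}$.*

*Proof.* We first show that a bound on the image gives interior gradient bounds, and also a global gradient bound when the boundary data are bounded in $C^3$.

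Otherwise, rescale a sequence of solutions at maximum points of $|dv|$. For the interior statement, use maximum points of $|dv|$ times the distance to the boundary of a small ball. By $W^{2,p}$ estimates, the rescaled maps subconverge in $C^1_{\rm loc}$. The limit is a bounded nonconstant ordinary harmonic map, defined either on $\mathbb R^m$ or on a half-space with constant boundary value. The first case contradicts Cheng's Liouville theorem [Ch]. In the second, the distance to the boundary value is bounded, subharmonic and zero on the boundary, so it vanishes.

Linear estimates now give $C^{2,\alpha}$ bounds, and hence compactness.

For existence, identify $Y$ with $T_oY$. Apply the continuity method in $W^{2,p}$, $p>m$, to $\tau(v)=tF(x,v)$ with the boundary data multiplied by $t$. At $t=0$ there is a constant solution. The inequality $L(d_o\circ v)\ge-|F|$ bounds the image and gives closedness.

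The linearization has index zero. A field $X$ in its kernel satisfies $L|X|^2\ge0$, because the curvature is nonpositive and each $b_{\xi_i}$ is convex. Thus $X=0$, which gives openness. ∎

The next lemma is the usual exhaustion argument, as in [Ni, GK].

**Lemma 2.** *If $w:M\to Y$ is smooth and $\|\tau(w)\|_*<\infty$, there is a harmonic map $u$ with $d(u,w)\le\|\tau(w)\|_*$.*

*Proof.* Let $u_\Omega$ be harmonic on $\Omega$ and equal to $w$ on $\partial\Omega$. Convexity of $d$ on $Y\times Y$ gives $L\,d(u_\Omega,w)\ge-|\tau(w)|$ wherever the distance is positive. So $d(u_\Omega,w)\le G_\Omega|\tau(w)|$. Apply Lemma 1 along an exhaustion. ∎

## 3. Moving a source

The hypothesis $m\ge3$ enters through the following lemma.

**Lemma 3.** *Let $W\subset M$ be open and connected, let $B\subset W$ be open and nonempty, and let $0\le a\in C_c^\infty(W)$. There are a compact set $Q\subset W$, smooth functions $\chi_k,a_k,r_k$ supported in $Q$, and connected open sets $U_k\subset Q$ such that*
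$$L\chi_k=a-a_k+r_k,\qquad \operatorname{supp}a_k\subset U_k,\qquad U_k\cap B\ne\emptyset,$$
*and, as $k\to\infty$,*
$$\sup|r_k|\to0,\qquad\|\chi_k\|_{W^{1,1}}\to0,\qquad\inf_M\chi_k\to0,\qquad\inf_{U_k}\chi_k\to\infty.$$

*Proof.* Choose connected smooth domains $W_0\Subset W_1\Subset W$ such that $W_0$ contains $\operatorname{supp}a$ and meets $B$. Let $G(x,y)$ be the Green function of $-L$ on $W_1$. It is smooth off the diagonal. On compact subsets it satisfies
$$G\asymp d(x,y)^{2-m},\qquad |\nabla_xG|\le Cd(x,y)^{1-m}.$$
Write $G_N=\min(G,N)$, which is a continuous kernel.

Approximate $a\,d\mathrm{vol}$ weakly by finite sums of positive point masses in $W_0$. Join the atoms of the $k$th sum and a point of $B$ by a compact regular curve $\Sigma_k\subset W_0$. Add to this sum a multiple of arclength on $\Sigma_k$ of total mass $1/k$, and call the result $\mu_k$.

Since $m\ge3$, we have $G\mu_k=\infty$ at every point of $\Sigma_k$. By monotone convergence and compactness, some $N=N(k)$ gives $G_N\mu_k>k+1$ on $\Sigma_k$. The same inequality then holds on a connected neighbourhood $U_k\subset W_0$ of $\Sigma_k$.

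Smooth $\mu_k$ to a function $0\le a_k\in C_c^\infty(U_k)$. If the smoothing is fine enough, then $Ga_k\ge G_Na_k>k$ on $U_k$, and still $a_k\to a$ weakly.

The map $y\mapsto G(\cdot,y)$ is continuous from $\overline{W_0}$ into both $W^{1,1}_{\rm loc}(W_1)$ and $C^1_{\rm loc}(W_1\setminus\overline{W_0})$. Hence $G(a_k-a)\to0$ in both spaces.

For fixed $N$, we have $Ga_k\ge G_Na_k\to G_Na$ locally uniformly. Also $G_Na\to Ga$ locally uniformly as $N\to\infty$. So the negative part of $G(a_k-a)$ tends to zero locally uniformly.

Now take $\chi_k=\theta\,G(a_k-a)$, where $0\le\theta\in C_c^\infty(W_1)$ equals $1$ near $\overline{W_0}$, and let $Q=\operatorname{supp}\theta$. ∎

**Proposition 4.** *Let $w:M\to Y$ be smooth, $F$ a force, and $(a,\xi)$ a source. Let $W\supset\operatorname{supp}a$ be open and connected, and let $B\subset W$ be open and nonempty. Let $\gamma$ be the geodesic from any ideal point $\xi'\ne\xi$ to $\xi$, and let $\delta>0$.*

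*Then there are a smooth map $w'$ and functions $0\le a^\pm\in C_c^\infty(B)$ with the following properties.*

1. *$w'=w$ outside a compact subset of $W$.*
2. *$d_{\mathcal C}(w')\le d_{\mathcal C}(w)+\delta$ for every closed convex set $\mathcal C\supset\gamma$.*
3. *$\|E'\|_*\le\|E\|_*+\delta$, where*
$$E=\tau(w)-F(x,w)-a\nabla b_\xi(w),$$
$$E'=\tau(w')-F(x,w')-a^+\nabla b_\xi(w')-a^-\nabla b_{\xi'}(w').$$

*Proof.* Take the objects of Lemma 3. We first fix a large number $R$, and then let $k\to\infty$. Constants denoted by $C$ may depend on $R$ but not on $k$.

**Step 1: paths that merge into $\gamma$.** Parametrize $\gamma$ by arclength, with $\gamma(+\infty)=\xi$. Work on a compact neighbourhood of $Q$, on which $d(w(x),\gamma(0))\le D$, say. For $R>D+3$ put $q=\gamma(R)$ and $e_0=\dot\gamma(R)$. Write
$$w(x)=\exp_q\big((c(x)-R)e(x)\big),\qquad c(x)=R-d(w(x),q),\qquad |e(x)|=1.$$
Then $|c|\le D$. Comparison with $\mathbb H^2$ gives $|e-e_0|\le C_0e^{-R}$, with $C_0>0$ independent of $R$.

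Let $\kappa$ be a smooth convex function with $\kappa(y)=\max(y,0)$ for $|y|\ge\varepsilon$. Define
$$\Psi(x,R+y)=\exp_q\big(y\,e(x)+\kappa(y)(e_0-e(x))\big).$$
For $t\le R-\varepsilon$, the path $\Psi(x,t)$ follows the geodesic through $w(x)$ and $q$, and $\Psi(x,c(x))=w(x)$. For $t\ge R+\varepsilon$ it equals $\gamma(t)$. In between, normal coordinates at $q$ give
$$|\nabla_t\partial_t\Psi|\le2\kappa''|e-e_0|+O(\varepsilon).$$
Fix $\varepsilon<\delta/3$ sufficiently small. There is then a smooth $\alpha\ge0$, supported in $(R-1,R+1)$, such that
$$|\nabla_t\partial_t\Psi(x,t)|\le\alpha(t),\qquad A:=\int\alpha\le3C_0e^{-R}.\tag{4}$$
Since $q\to\xi$ as $R\to\infty$, we also have
$$\epsilon_R:=\sup_Q|\partial_t\Psi(x,c(x))+\nabla b_\xi(w(x))|\longrightarrow0.\tag{5}$$

**Step 2: definition of $w'$.** Put $h=c+\chi_k$ and $T_k=\{h>R+1\}\subset Q$. For large $k$, the open set $T_k$ contains $U_k$. Its volume tends to zero.

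The space $L\,C_c^\infty(U_k)+C_c^\infty(U_k\cap B)$ is dense in $L^m(U_k)$. Indeed, a function annihilating this space solves $L^*y=0$ on $U_k$ and vanishes on $U_k\cap B$. Since $U_k$ is connected, it vanishes identically by unique continuation [Ar].

We can therefore choose $z\in C_c^\infty(U_k)$ and $a'\in C_c^\infty(U_k\cap B)$ with
$$Lz=a_k-a'+r_k',\qquad\|r_k'\|_{L^m}\le1/k.$$
Write $a'=a^+-a^-$ with $0\le a^\pm\in C_c^\infty(U_k\cap B)$. Set
$$w'=\gamma(h+z)\ \text{ on }T_k,\qquad w'=\Psi(x,h)\ \text{ on }Q\setminus T_k,\qquad w'=w\ \text{ off }Q.$$
This map is smooth and satisfies assertion 1.

Since $\inf\chi_k\to0$, for large $k$ each point $w'(x)$ lies within $\delta$ of $[w(x),q]\cup\gamma$. Convexity of $d_{\mathcal C}$ gives assertion 2.

**Step 3: the error on $T_k$.** Along $\gamma$ we have $\nabla b_\xi=-\dot\gamma$ and $\nabla b_{\xi'}=\dot\gamma$. On $T_k$ we also have $\tau(w')=L(h+z)\dot\gamma$. Hence
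$$E'=(Lc+a+r_k+r_k')\dot\gamma-F(x,w').$$
All terms except $r_k'$ are bounded independently of $k$. By (3), $\|1_{T_k}E'\|_*\to0$.

**Step 4: the error on $Q\setminus T_k$.** Here $a_k=a^\pm=0$ and $-D-1\le h\le R+1$. The chain rule gives
$$\tau(w')=\Big[\tau(\Psi(\cdot,t))+2\nabla_{\nabla h}\partial_t\Psi+(Lc+a+r_k)\partial_t\Psi+|\nabla h|^2\nabla_t\partial_t\Psi\Big]_{t=h}.$$
The same formula gives $\tau(w)$ if we replace $h$ by $c$ and omit $a+r_k$. In that case its last term vanishes. Subtracting, and using (4) and (5), we obtain
$$|E'|\le|E|+\epsilon_Ra+C\big(|\chi_k|+|r_k|+|\nabla\chi_k|\big)+\alpha(h)|\nabla h|^2.\tag{6}$$
On this region $|\chi_k|+|r_k|$ is uniformly bounded and tends to zero in measure. By (3), its contribution to $\|E'\|_*$ tends to zero. Two terms remain.

*The term $|\nabla\chi_k|$.* Choose a smooth concave function $\Lambda_1$ that satisfies $\Lambda_1''\le-1$ on $[-1,R+D+1]$ and is constant on $[R+D+2,\infty)$. For large $k$ we have $\Lambda_1'(\chi_k)a_k=0$. Thus $f_k=1_{Q\setminus T_k}|\nabla\chi_k|$ satisfies
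$$f_k^2\le-L(\Lambda_1(\chi_k))+C1_Q.$$
By (2), $\|f_k^2\|_*\le C$. For each $N>0$,
$$f_k\le\min(f_k,N)+f_k^2/N,$$
and the first summand tends to zero in $L^m$. Letting $k\to\infty$ and then $N\to\infty$ gives $\|f_k\|_*\to0$.

*The term $\alpha(h)|\nabla h|^2$.* Let $\Lambda'(t)=\int_t^\infty\alpha$, and let $\psi=\Lambda(h)-\Lambda(c)$, extended by zero outside $Q$. Then $\operatorname{osc}\psi\le A(R+D+2)$. Since $\Lambda'(h)a_k=0$ and $\Lambda'(c)=A$, we have
$$\alpha(h)|\nabla h|^2=-L\psi+\Lambda'(h)(a+r_k)+(\Lambda'(h)-A)Lc.$$
The last term is supported in $Q$ and tends to zero in $L^m$. By (2) and (3), the norm of the left side is at most $A(R+D+2)+A\|a\|_*+o(1)$.

Outside $Q$ we have $E'=E$. Altogether,
$$\limsup_{k\to\infty}\|E'\|_*\le\|E\|_*+(\epsilon_R+A)\|a\|_*+A(R+D+2).$$
By (4) and (5), choosing first $R$ and then $k$ large proves assertion 3. ∎

## 4. Proof of Theorem A

**Constant data.** Suppose $\varphi\equiv\xi$ has a harmonic extension $u$. Let $\overline{\mathcal C}$ be a convex neighbourhood of $\xi$. Then $d_{\mathcal C}\circ u$ vanishes near $\partial M$. By (1), the function $d_{\mathcal C}\circ u-\varepsilon s$ has no positive maximum, for any $\varepsilon>0$. So $u(M)\subset\mathcal C$ for every such $\mathcal C$, which contradicts (Y1). This proves part 1.

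From now on, $\varphi$ is nonconstant on each component of $\partial M$.

### Corridors

Fix metrics on the compact spaces $\overline M$ and $\overline Y$. Since $\overline Y$ is a closed ball, $\varphi$ has a continuous extension $\hat\varphi:\overline M\to\overline Y$. For $O\subset\overline M$ put
$$\operatorname{size}(O)=\sup_{x\in O}\operatorname{dist}(x,\partial M)+\operatorname{diam}\hat\varphi(O).$$
Let $Z\subset\partial M$ be the set of points at which $\varphi$ is not locally constant. It has two properties.

**(Z1)** Every component of a fibre of $\varphi$ meets $Z$. Otherwise that component would be open and closed in $\partial M$.

**(Z2)** If $O$ is an open set meeting $Z$, then $\varphi(O\cap Z)$ is infinite. Indeed, $\varphi(O\cap\partial M)$ contains a nondegenerate connected set, while $\varphi(\partial M\setminus Z)$ is countable.

A *corridor* for a source $(a,\xi)$ is a connected open set $O\subset\overline M$ that contains $\operatorname{supp}a$ and a point $\zeta\in Z$ with $\varphi(\zeta)=\xi$. Note that $O\cap M$ is connected.

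Choose a locally finite family of open sets $B_i''\Subset B_i'\Subset B_i\Subset M$ such that the $B_i''$ cover $M$ and $\operatorname{diam}B_i\to0$ in $\overline M$. There are connected open sets $O_i\subset\overline M$ with
$$B_i\subset O_i,\qquad O_i\cap Z\ne\emptyset,\qquad\operatorname{size}(O_i)\to0.$$
To see this, fix $\varepsilon>0$. For each $\zeta\in\partial M$, take the component containing $\zeta$ of
$$\{x:\operatorname{dist}(x,\partial M)<\varepsilon,\ \operatorname{dist}(\hat\varphi(x),\varphi(\zeta))<\varepsilon\}.$$
These components are open, have size at most $3\varepsilon$, meet $Z$ by (Z1), and cover $\partial M$. By compactness, each $B_i$ with $i$ large lies in one of them. Make a diagonal choice as $\varepsilon\to0$, using $O_i=\overline M$ for finitely many $i$.

By (Z2), choose distinct points $\xi_{i1},\xi_{i2},\xi_{i3}\in\varphi(O_i\cap Z)$. Put $P_i=\sum_lb_{\xi_{il}}$.

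### A forced solution with boundary value $\varphi$

Choose $R_i\ge1$ so that the inequality in (Y2) holds for $P_i$ outside the ball $B(o,R_i)$, and so that this ball meets the geodesic $(\xi_{i1},\xi_{i2})$. Then choose, in order:

* a smooth function $\rho$ on $M$ with $\rho\ge R_i$ on $B_i$ for every $i$;
* smooth functions $\psi_i\ge1$ with $\psi_i=1$ on $B_i''$ and $\psi_i>2\rho$ on $\partial B_i'$;
* constants $A_i>\max_{\overline{B_i'}}(2|L\rho|+|L\psi_i|)$;
* functions $0\le a_i\in C_c^\infty(B_i)$ with $a_i=A_i$ on $B_i'$.

Let $F_0=\sum a_i\nabla P_i$. Its sources $(a_i,\xi_{il})$ have corridors $O_i$.

Solve $\tau(v)=F_0(x,v)$ on exhausting domains, with constant boundary value $o$. At a positive maximum of $d_o\circ v-\rho$, (1) and (Y2) would give $\frac12\sum a_i\le L\rho$. This is excluded by the choice of the $A_i$. Lemma 1 therefore gives a global solution $v$ with $d_o\circ v\le\rho$.

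Let $\zeta\in\partial M$, and let $\overline{\mathcal C}$ be a convex neighbourhood of $\varphi(\zeta)$. We claim that
$$d_{\mathcal C}(v(x))\le1\quad\text{for all }x\in M\text{ sufficiently near }\zeta.\tag{7}$$
Suppose $x\in B_i''$ is close enough to $\zeta$. Then $\hat\varphi(O_j)\subset\overline{\mathcal C}$ whenever $B_j$ meets $B_i$. In particular, $\mathcal C$ contains the geodesic $(\xi_{i1},\xi_{i2})$, so $d_{\mathcal C}\circ v\le2\rho$ on $B_i$.

A positive maximum of $d_{\mathcal C}\circ v-\psi_i$ on $\overline{B_i'}$ would therefore be interior. At such a point, (1) and (Y3) would give $\frac32A_i\le L\psi_i$, a contradiction. This proves (7).

Fix $0<\delta<1$. Approximate $v$ in the strong $C^2$ topology by a smooth map $w_0$. Since some positive continuous function has finite $*$-norm, we can arrange that
$$d(w_0,v)\le1,\qquad\|\tau(w_0)-F_0(x,w_0)\|_*\le\delta.$$

### Removing the sources

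At step $j\ge1$, select one source $(a,\xi)$ of $F_{j-1}$. Let $O^{(j)}$ be its corridor, and let $\zeta\in O^{(j)}\cap Z$ satisfy $\varphi(\zeta)=\xi$.

Choose a connected open neighbourhood $O'\subset O^{(j)}$ of $\zeta$ with size at most $1/j$. By (Z2), choose $\xi'\in\varphi(O'\cap Z)$ different from $\xi$. Apply Proposition 4 to $w_{j-1}$, with
$$W=O^{(j)}\cap M,\qquad B=O'\cap M,$$
with tolerance $2^{-j}\delta$, and with $F$ the sum over all the other sources.

This gives a map $w_j$ and a force $F_j$ in which $(a,\xi)$ has been replaced by $(a^+,\xi)$ and $(a^-,\xi')$. Both new sources have corridor $O'$. At every step,
$$\|\tau(w_j)-F_j(x,w_j)\|_*\le2\delta.$$

At odd steps select the next original source. At even steps select the oldest remaining source among those created by the process. Then every source is eventually selected.

For each $\varepsilon>0$, only finitely many sources in the entire process have corridors of size greater than $\varepsilon$. So each compact subset of $M$ meets the corridors of only finitely many sources. On such a set, $w_j$ is eventually independent of $j$, and $F_j$ eventually vanishes. Hence $w=\lim w_j$ is smooth and $\|\tau(w)\|_*\le2\delta$.

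Lemma 2 gives a harmonic map $u$ with $d(u,w)\le2\delta$.

### Boundary values

Let $\zeta\in\partial M$, and let $\overline{\mathcal C}$ be a convex neighbourhood of $\varphi(\zeta)$. Each step changes the map only on a compact subset of $M$. So if $x$ is close to $\zeta$, its value is changed only at steps with $j$ large and $x\in O^{(j)}$.

Since $\operatorname{size}(O^{(j)})\to0$, for $x$ close enough to $\zeta$ all these steps satisfy $\hat\varphi(O^{(j)})\subset\overline{\mathcal C}$. The geodesics used in them therefore lie in $\mathcal C$. Assertion 2 of Proposition 4 and (7) give
$$d_{\mathcal C}(u(x))\le1+1+\delta+2\delta\le5.$$
Points at bounded distance have the same limits at infinity. Since $\overline{\mathcal C}$ can be arbitrarily small, $u(x)\to\varphi(\zeta)$ as $x\to\zeta$. This proves part 2.

### Approximation

For part 3 we modify the starting data. Discard the finitely many sources whose corridors meet $K$. Change $w_0$ on a compact set so that it equals $u_0$ near $K$.

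The new error vanishes near $K$ and equals the old error outside a compact set. It is therefore the sum of a field of $*$-norm at most $\delta$ and a continuous field $X$ compactly supported in $M\setminus K$.

At each $p\in Y$, the vectors $\nabla b_\xi(p)$ fill the unit sphere. Locally we may thus choose $\dim Y+1$ of these fields that form a simplex with $0$ in its interior. A partition of unity writes $X$ as a finite sum $\sum a\,\nabla b_\xi(w_0)$, with continuous coefficients $a\ge0$ compactly supported in $M\setminus K$.

Smooth these coefficients, at a cost of at most $\delta$ in norm, and add the resulting sources to $F_0$. Since $\varphi$ is onto, (Z1) shows that $\overline M\setminus K$ is a corridor for each of them.

Now run the same construction. No corridor meets $K$, so $w=u_0$ on $K$. Hence $d(u,u_0)\le3\delta$ on $K$. ∎

## 5. Proof of Theorem B

Let $\mathbb D$ be the unit disc, with hyperbolic density $\sigma=4(1-|z|^2)^{-2}$, and let $\mathbb D_r=\{|z|<r\}$. In this section $\Delta$, diameters and absolute values are Euclidean. After a reflection, we may assume that the given homeomorphism $\varphi$ preserves orientation.

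The idea is to change the boundary values of a harmonic diffeomorphism while barely changing it on a large compact set. We do this by making its Hopf differential very large along prescribed arcs. The behaviour of harmonic maps with large Hopf differential is familiar from Wolf [Wo] and Minsky [Mi]. We derive what we need by compactness.

### Standard facts

For a harmonic map $v$ from a plane domain to $(\mathbb D,\sigma)$, put
$$H=\sigma(v)|v_z|^2,\qquad\Phi=\sigma(v)v_z\overline{v_{\bar z}}.$$
The Hopf coefficient $\Phi$ is holomorphic. Where $H>0$,
$$\Delta\log H=2H-2|\Phi|^2/H,\qquad v^*\sigma=2\operatorname{Re}(\Phi\,dz^2)+(H+|\Phi|^2/H)|dz|^2.\tag{8}$$
Call $v$ *positive* if $H>|\Phi|$, that is, if its Jacobian is positive.

Wan [Wa] proved that every holomorphic $\Phi$ on $\mathbb D$ with $|\Phi|/\sigma$ bounded is the Hopf coefficient of a positive quasiconformal harmonic diffeomorphism of $\mathbb D$, and that $H\ge\sigma$ for this map. Such a map extends to a homeomorphism of $\overline{\mathbb D}$. Let $\mathcal H$ be the class of these maps for which $\Phi$ is entire.

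If $v$ is positive and $|\Phi|\le A$ on a disc of radius $t$ about $z$, then
$$H(z)\le C(A+t^{-2}).\tag{9}$$
Indeed, $\Delta\log H\ge H$ wherever $H\ge2A$, and one compares $H$ with twice the hyperbolic density of that disc.

Consequently, positive maps with locally bounded Hopf coefficients subconverge smoothly, after composition with isometries. A limit with $H>0$ is either positive or has $H\equiv|\Phi|$. This follows from the strong maximum principle applied to $\log(H/|\Phi|)$.

We will identify such limits in three situations.

**(R1)** On $\mathbb D$, a bounded $\Phi$ determines $H$, provided $H\ge\sigma$. By (9), the logarithm $y$ of the ratio of two solutions is bounded. By (8), $\Delta y\ge2\sigma y$ where $y>0$. The Omori–Yau maximum principle gives $y\le0$, and symmetry gives $y=0$.

**(R2)** On a half-plane, if $\Phi=0$ and $H$ is at least the hyperbolic density, then $v$ is an isometry. This is the Schwarz–Pick lemma.

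**(R3)** On $\mathbb C$, if $\Phi=1$, then $v(z)=\gamma(2\operatorname{Re}z)$ for a unit speed geodesic $\gamma$. Here $H\ge1$ is bounded by (9), so (8) and the Omori–Yau principle give $H=1$. Thus $v^*\sigma=4\,dx^2$.

### Changing the boundary values

Let $\omega$ be the modulus of continuity of $\theta\mapsto\varphi(e^{i\theta})$.

**Proposition 5.** *Let $u\in\mathcal H$ and $\varepsilon>0$. Suppose that the circle map $u^{-1}\circ\varphi$ has a lift to $\mathbb R$ within $\varepsilon$ of the identity. For every $\delta>0$ there is $u'\in\mathcal H$ such that*

* *$|u'-\varphi|<\delta$ on $\partial\mathbb D$;*
* *$|u'-u|<\delta$ on $\overline{\mathbb D}_{1-\delta}$;*
* *$|u'-u|<\omega(3\varepsilon)+\delta$ on $\overline{\mathbb D}$.*

*Proof.* Let $\Phi$ be the Hopf coefficient of $u$. Take $N$ equally spaced points $\zeta_\nu=e^{i\theta_\nu}$, with $2\pi/N<\varepsilon/2$ and $\omega(4\pi/N)<\delta/10$. Write
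$$\eta_\nu=u^{-1}\varphi(\zeta_\nu)=e^{i\theta'_\nu},$$
using the given lift, so that $|\theta'_\nu-\theta_\nu|\le\varepsilon$. For $r<1$ close to $1$, the spirals
$$S_\nu(t)=r^{1-t}\exp\big(i(1-t)\theta'_\nu+it\theta_\nu\big),\qquad0\le t\le1,$$
are disjoint and join $r\eta_\nu$ to $\zeta_\nu$.

**Step 1: an entire function.** We construct an entire function $g$ without critical points, with $\operatorname{Re}g<0$ on $\overline{\mathbb D}_r$. We also construct disjoint arcs $\Gamma_\nu$, as close to $S_\nu$ as we wish, that cross the annulus $r<|z|<1$ from $r\eta_\nu$ to the unit circle. Each $\Gamma_\nu$ contains a point $x_\nu$ with two properties.

* The part before $x_\nu$, called the *head*, lies in $\{\operatorname{Re}g<0\}$ and within $O(1-r)$ of $\eta_\nu$.
* From slightly before $x_\nu$ onwards, $g$ is real and increasing on $\Gamma_\nu$, with $g(x_\nu)=0$. This part meets $\partial\mathbb D$ transversally.

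Put $t_0=1-r$. Let $\mathcal R=[t_0,1+\kappa]+i[-\kappa,\kappa]$ with $\kappa$ small, and let
$$X=\overline{\mathbb D}_r\cup\bigcup_\nu S_\nu([0,t_0]\cup\mathcal R).$$
This compact set is contractible and has connected complement.

Define $g_0=z-2$ on $\overline{\mathbb D}_r$, and $g_0(S_\nu(t))=t-2t_0$ for $t\in\mathcal R$. On each connecting arc, let $g_0$ trace a regular $C^1$ curve in the left half-plane, matching values and derivatives at both ends.

Then $dg_0/dz$ has a logarithm that is continuous on $X$ and holomorphic in its interior. By Mergelyan's theorem, approximate this logarithm by a polynomial $p$, and set $g(z)=-2+\int_0^ze^p$. Both $g$ and $g'$ approximate their counterparts uniformly on $X$.

Inside $S_\nu(\mathcal R)$, the set $\{\operatorname{Im}g=0\}$ is an arc that is $C^1$-close to the spiral. To obtain $\Gamma_\nu$, follow $S_\nu$, switch to this level arc near $t=3t_0/2$, and continue to $\partial\mathbb D$.

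**Step 2: a large Hopf differential.** Let $u_\lambda\in\mathcal H$ have Hopf coefficient
$$\Phi_\lambda=\Phi+\lambda^2e^{\lambda g}(g')^2.$$
Normalize it to have the same value as $u$ at $0$, and the same argument of the $z$-derivative there. For large $\lambda$,
$$H_\lambda\ge\sigma_\lambda:=\frac{\lambda^2|g'|^2}{(2-\lambda\operatorname{Re}g)^2}\qquad\text{on }\mathbb D\cap\{\operatorname{Re}g<0\}.\tag{10}$$
This holds where $\operatorname{Re}g=0$ because $H_\lambda\ge|\Phi_\lambda|$. It holds near $\partial\mathbb D$ because $H_\lambda\ge\sigma$. The maximum principle gives it elsewhere, since $\Delta\log\sigma_\lambda=2\sigma_\lambda$ and $\Delta\log H_\lambda\le2H_\lambda$.

Let $\Omega_r$ be the component of $\mathbb D\cap\{\operatorname{Re}g<0\}$ containing $\overline{\mathbb D}_r$. It contains all the heads. Along a sequence $\lambda\to\infty$, the maps $u_\lambda$ converge smoothly on compact subsets of $\Omega_r$ to a harmonic map $v_r$. This map has Hopf coefficient $\Phi$, and
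$$H_{v_r}\ge\max\{\sigma,\ |g'|^2/(\operatorname{Re}g)^2\}.$$
So $H_{v_r}|dz|^2$ is complete, and $|\Phi|/H_{v_r}\to0$ at $\partial\Omega_r$. It follows that $v_r$ is positive and that $\sup|\Phi|/H_{v_r}<1$. By (8), $v_r^*\sigma$ is complete. Thus $v_r:\Omega_r\to\mathbb D$ is a covering, and hence a diffeomorphism.

**Step 3: letting $r\to1$.** By (R1) and the normalization, $v_r\to u$ locally uniformly. We need the stronger statement
$$\sup_{\overline{\mathbb D}_r\,\cup\,\text{heads}}|v_r-u|\longrightarrow0.\tag{11}$$
Since $|(v_r)_{\bar z}|^2\le|\Phi|/4$ and $v_r$ is injective, its Euclidean Dirichlet integral is at most $2\pi+\int_{\mathbb D}|\Phi|$.

Let $J\subset\Omega_r$ be a connected set lying within a small distance $t$ of a point of $\partial\mathbb D$. By the length–area inequality, some circle about that point, of radius in $(t,\sqrt t)$, meets $\Omega_r$ in arcs whose images have total Euclidean length at most $C(\log(1/t))^{-1/2}$.

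Since $\Omega_r$ is simply connected, one of these arcs separates $J$ from $0$. Its image is a short crosscut of $\mathbb D$ separating $v_r(J)$ from $u(0)$. Therefore
$$\operatorname{diam}v_r(J)\le C(\log(1/t))^{-1/2},$$
with $C$ independent of $r$.

Fix $r_0$ close to $1$. Apply this estimate to radial segments from $|z|=r_0$ to $|z|=r$, and to the union of $[r_0\eta_\nu,r\eta_\nu]$ with the head of $\Gamma_\nu$. Letting $r\to1$ and then $r_0\to1$ proves (11).

**Step 4: the rest of each arc has small image.** Fix $r$, $g$ and $\nu$. Use $g$ as a coordinate near the level part of $\Gamma_\nu$. Let $\Gamma(s_1)$ be the subarc $-s_1\le g<s_*$, where $s_*>0$ is the value of $g$ at its endpoint on $\partial\mathbb D$. We claim that, along our sequence of $\lambda$,
$$\lim_{s_1\downarrow0}\ \limsup_{\lambda\to\infty}\ \operatorname{diam}u_\lambda(\Gamma(s_1))=0.\tag{12}$$

In the coordinate $g$, the Hopf coefficient is $\lambda^2e^{\lambda g}+O(1)$. Put $\ell=\lambda^{-1}e^{-\lambda s_*/2}$. For a large constant $T$, divide $\Gamma(s_1)$ into five pieces at the parameter values
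$$-T/\lambda,\qquad T/\lambda,\qquad s_*-T\ell,\qquad s_*-\ell/T.$$
The images of the second and fourth pieces have hyperbolic length bounded independently of $\lambda$. This follows from (9), applied in the coordinates $\lambda g$ and $(g-s_*)/\ell$ respectively.

Let $\vartheta$ be the angle at which $\Gamma_\nu$ meets the circle, and fix $\kappa_0\in(|\cos\vartheta|,1)$. We show that, for $T$ large, $s_1$ small, and all sufficiently large $\lambda$, the images of the other three pieces have geodesic curvature at most $\kappa_0$ in absolute value.

If not, there is a sequence of offending parameter values $s$, with $T\to\infty$, $s_1\to0$, and $\lambda\to\infty$ as fast as we wish. Rescale about these points and normalize by isometries. There are three cases.

* *First piece.* Use $Z=g/|s|$ on the left half-plane. Since $s\to0$ and $\lambda|s|\to\infty$, the Hopf coefficient tends locally to $0$. By (10), the limit has $H\ge(\operatorname{Re}Z)^{-2}$. By (R2), it maps the negative real axis to a geodesic.

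* *Third piece.* Use $Z=\lambda e^{\lambda s/2}(g-s)$. The function $s\mapsto\lambda e^{\lambda s/2}(s_*-s)$ is log-concave, and it is at least $T/2$ at both ends of the piece. By transversality, the rescaled domains therefore exhaust $\mathbb C$. The Hopf coefficient is $\exp(e^{-\lambda s/2}Z)+o(1)$, which tends to $1$. By (R3), the limit maps the real axis to a geodesic, with speed $2$.

* *Fifth piece.* Use $Z=(g-s_*)/(s_*-s)$. The domains converge to a half-plane whose boundary meets the negative real axis at angle $\vartheta$. The Hopf coefficient is locally $O(T^{-2})+o(1)$. Since $H_\lambda\ge\sigma$, (R2) shows that the limit is an isometry. The limiting curve has curvature $|\cos\vartheta|$.

In each case smooth convergence gives a contradiction. This proves the curvature bound.

A curve in $\mathbb H^2$ with curvature at most $\kappa_0<1$ in absolute value is a uniform quasigeodesic. Thus each of the five image pieces is within a bounded Hausdorff distance of a geodesic segment or ray. The bound is independent of $\lambda$ and of small $s_1$.

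Now take any closed hyperbolic ball about $0$. Since $v_r$ is a diffeomorphism onto $\mathbb D$, there is a compact set $K'\subset\Omega_r$ such that $u_\lambda(K')$ contains this ball for all large $\lambda$. For small $s_1$, the arc $\Gamma(s_1)$ misses $K'$. Since $u_\lambda$ is injective, the image of this arc misses the ball.

Geodesic segments that avoid larger and larger balls have Euclidean diameters tending to zero, and so do their bounded hyperbolic neighbourhoods. This proves (12).

**Step 5: conclusion.** Let $\delta'>0$ be small compared with $\delta$ and with the distances between the points $\varphi(\zeta_\nu)$. Choose $r>1-\delta$ close to $1$, then $s_1$ small, and then $\lambda$ large. By (11), (12) and the convergence on compact subsets of $\Omega_r$, the map $u'=u_\lambda$ satisfies
$$|u'-u|<\delta'\ \text{ on }\overline{\mathbb D}_r,\qquad|u'-\varphi(\zeta_\nu)|<\delta'\ \text{ on }\Gamma_\nu.$$

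Consider the closed cell of the annulus between $\Gamma_\nu$ and $\Gamma_{\nu+1}$. Its inner arc and its two sides are mapped close to $\varphi([\zeta_\nu,\zeta_{\nu+1}])$. So is its outer arc, because $u'$ preserves the cyclic order on the circle.

The boundary of the cell is therefore mapped into the Euclidean disc of radius $\delta/2$ about $\varphi(\zeta_\nu)$. Since $u'$ is a homeomorphism, the whole cell is mapped into that disc. This gives $|u'-\varphi|<\delta$ on the circle.

A point $z$ of the cell has argument within $2\varepsilon$ of $\theta_\nu$. Hence $u(z/|z|)=\varphi(e^{i\theta})$ for some $\theta$ with $|\theta-\theta_\nu|\le3\varepsilon$. For $r$ close to $1$ we also have $|u(z)-u(z/|z|)|<\delta/2$. Thus $|u'(z)-u(z)|<\omega(3\varepsilon)+\delta$. ∎

### Passing to the limit

Start with $u_1=\mathrm{id}$ and any admissible $\varepsilon_1$. For $j\ge2$, choose $\varepsilon_j>0$ with $\omega(3\varepsilon_j)\le2^{-j}$. Obtain $u_{j+1}$ from $u_j$ by Proposition 5, taking $\delta\le2^{-j}$ so small that:

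* $u_{j+1}$ satisfies the hypothesis of the proposition with $\varepsilon_{j+1}$;
* the hyperbolic distance between $u_j$ and $u_{j+1}$ is at most $2^{-j}$ on $\overline{\mathbb D}_{1-2^{-j}}$.

The maps converge uniformly on $\overline{\mathbb D}$ to a map $u$ with boundary value $\varphi$. By the second condition, $u$ maps $\mathbb D$ harmonically into $\mathbb D$. It satisfies $H\ge\sigma$.

The map $u:\mathbb D\to\mathbb D$ is proper of degree one, so its Jacobian does not vanish identically. Hence $u$ is positive. A proper local diffeomorphism of the disc is a diffeomorphism, and Theorem B follows. ∎

## 6. The Poincaré ball

**Proposition 6.** *For $k\ge2$, the unit ball in $\mathbb C^k$ with the metric $4(1-|z|^2)^{-2}|dz|^2$ has a Hermitian harmonic self-diffeomorphism that extends to the identity on the boundary.*

*Proof.* The Hermitian harmonic map equation is unchanged by a conformal change of the domain metric. It therefore suffices to find an ordinary harmonic diffeomorphism from a Euclidean ball in $\mathbb R^m$, $m=2k$, onto $\mathbb H^m$.

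We use the classical radial ansatz $x\mapsto\exp_o(y(|x|)x/|x|)$. The equation becomes
$$(r^{m-1}y')'=(m-1)r^{m-3}\sinh y\cosh y.$$
With $y=rf$, it reads
$$f''+\frac{m+1}{r}f'=(m-1)r^{-3}\big(\tfrac12\sinh(2rf)-rf\big).$$
The right side is smooth in $(r^2,f)$, so there is a smooth even local solution with $f(0)=1$. The first equation shows that $y'>0$ for as long as the solution exists.

Suppose it exists for all $r$. That equation then gives $y'\ge c/r$ for large $r$, so $y$ is unbounded. On the other hand, $\Delta y\ge c\,y^3/|x|^2$. The Keller–Osserman estimate on the balls $B(x,|x|/2)$ then bounds $y$ uniformly, a contradiction.

Thus $y$ increases to infinity at a finite radius. Rescaling that radius to $1$ gives the required map. ∎
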